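\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[Magnetic ground state energy and shape]{The magnetic ground state energy determines\\ the shape of an analytic planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

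\begin{document}

\begin{abstract}
We consider the Laplacian with a constant magnetic field $B$ and a Neumann or Robin condition in a smooth, bounded, simply connected planar domain. We prove that the lowest eigenvalue, known for all large $B$, determines every analytic domain of this class among all the smooth ones. No symmetry, convexity or non-degeneracy is assumed. A generic smooth domain is determined as well. In particular, the third critical field of a superconductor determines its shape. The information is carried by tunneling around the boundary, which we amplify by making $B$ complex. For every smooth domain of the class, the lowest eigenvalue determines the area, the perimeter, the distribution of the curvature and, modulo $\OO(B^{-\infty})$, the whole low-lying spectrum.
\end{abstract}

\maketitle

\section{Introduction}

A strongly attractive Robin condition and a strong magnetic field act in the same way on the low-lying states of a planar Laplacian. The states are pressed against the boundary, along which they move in a potential proportional to minus the curvature. For the Robin Laplacian, Helffer, Kachmar and Raymond \cite{HKR} proved that this picture remains correct at the exponentially small scale of tunneling. They expected the same for the magnetic Laplacian of superconductivity, and this was confirmed in \cite{BHR}.

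The power series expansion of the ground state energy sees only the points of maximal curvature, whereas the tunneling terms involve the entire boundary. One may therefore ask how much of the geometry these terms contain. We show that, in the magnetic case and for an analytic boundary, they contain all of it.

\subsection{Definition of the operator}
All our domains satisfy the following condition.

\begin{assumption}\label{hyp}
The domain $\Omega\subset\R^2$ is bounded and simply connected, and its boundary $\Gamma$ is of class $\mathcal C^\infty$.
\end{assumption}

We write $|\Omega|$ for the area, $L$ for the perimeter, $s\in\R/L\Z$ for the counter-clockwise arc-length and $\kappa(s)$ for the curvature, so that $\int_\Gamma\kappa\,ds=2\pi$. A Robin parameter $\alpha\in\R$ is fixed throughout, and $\alpha=0$ is the Neumann case. Let $\mathbf A(x)=\frac12(-x_2,x_1)$. For $B\in\CC$, let $\mathcal L_B$ be the operator associated with the form
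\[
\mathcal Q_B(u,v)=\int_\Omega(-i\nabla-B\mathbf A)u\cdot\overline{(-i\nabla-\bar B\mathbf A)v}\,dx+\alpha\int_\Gamma u\bar v\,ds\,,\qquad u,v\in H^1(\Omega)\,.
\]
This is a holomorphic family of operators with compact resolvent. For real $B$, the operator is self-adjoint, and we denote by $\lambda_n(B)=\lambda_n(B,\Omega)$ its eigenvalues, counted with multiplicity.

\subsection{Known results}

\subsubsection{About the strong field limit}
For $\alpha=0$, Helffer and Morame \cite{HM} proved that
\[
\lambda_1(B)=\Theta_0B-C_1\kappa_{\max}B^{1/2}+o(B^{1/2})\,,
\]
with universal constants $\Theta_0\in(0,1)$ and $C_1>0$. By the diamagnetic inequality and the trace inequality $\int_\Gamma|u|^2\leq CB^{-1/2}\|\nabla|u|\|^2+CB^{1/2}\|u\|^2$, it follows that, for every $\alpha$,
\begin{equation}\label{eq.rough}
\lambda_1(B)=\Theta_0B+\OO(B^{1/2})\,.
\end{equation}
When $\alpha=0$ and $\kappa$ has a unique, non-degenerate maximum, Fournais and Helffer \cite{FH1} obtained a complete expansion, which depends only on the Taylor series of $\kappa$ at that point. For two symmetric maxima, Bonnaillie-No\"el, H\'erau and Raymond \cite{BHR} computed $\lambda_2-\lambda_1$. For an ellipse, this gap has amplitude $\exp(-cB^{1/4})$, up to a power of $B$, and oscillates with the flux $B|\Omega|$. See \cite{HKS} for other flux effects and \cite{FLRV} for the effective operator with a Robin condition.

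\subsubsection{About inverse spectral problems}
The Dirichlet spectrum does not determine a planar domain \cite{GWW}, and the Steklov spectrum fails to do so even for strictly convex domains \cite{HST}. On the positive side, Zelditch \cite{Ze} recovers analytic domains with a mirror symmetry, under non-degeneracy conditions, from the Dirichlet or Neumann spectrum. Hezari and Zelditch \cite{HZ} recover nearly circular ellipses among smooth domains.

More can be said when a parameter is available; see \cite{HKLO} for a varying Robin parameter in dimension one. The result closest to ours is due to Colin de Verdi\`ere \cite{CdV2}, who recovers a generic potential on an interval from all the semiclassical eigenvalues below a fixed energy. We know of no earlier result in which one eigenvalue of $\mathcal L_B$ determines a general domain.

\subsection{Statement of the main results}
Below, \emph{generic} means belonging to a certain residual subset of the space of smooth embeddings of the circle in $\R^2$. A sufficient condition is given in Assumption~\ref{hyp.rigid}.

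\begin{theorem}\label{thm.main}
Let $\Omega_1$ and $\Omega_2$ satisfy Assumption~\ref{hyp}, and suppose that
\begin{equation}\label{eq.equal}
\lambda_1(B,\Omega_1)=\lambda_1(B,\Omega_2)\qquad\text{for all sufficiently large }B\,.
\end{equation}
If the boundary of $\Omega_1$ is real analytic, or if it is generic, then $\Omega_2$ is the image of $\Omega_1$ by an isometry of the plane.
\end{theorem}

The main step of the proof holds for all smooth domains.

\begin{theorem}\label{thm.smooth}
Let $\Omega_1$ and $\Omega_2$ satisfy Assumption~\ref{hyp} and \eqref{eq.equal}.
\begin{enumerate}[\rm i)]
\item The two domains have the same area and the same perimeter, and the images of the arc-length measures under their curvatures coincide.
\item For every $M>0$, as $B\to+\infty$,
\[
\lambda_n(B,\Omega_1)-\lambda_n(B,\Omega_2)=\OO(B^{-\infty})\,,
\]
uniformly for the indices $n$ such that $\lambda_n(B,\Omega_1)\leq\Theta_0B+MB^{1/2}$.
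\end{enumerate}
\end{theorem}

Theorem~\ref{thm.smooth} is a statement beyond all orders. Indeed, if we deform $\Gamma$ slightly, away from a unique non-degenerate maximum of the curvature, we can change the area without changing any term of the expansion in \cite{FH1}.

Let $H_{C_3}(\varkappa,\Omega)$ be the third critical field of a cylindrical superconductor with cross-section $\Omega$ and Ginzburg--Landau parameter $\varkappa$. For large $\varkappa$, it is the unique solution $H$ of $\lambda_1(\varkappa H)=\varkappa^2$, with $\alpha=0$ (see \cite{FH2,FH3}). Taking $\varkappa=\lambda_1(B,\Omega_1)^{1/2}$, we obtain the following consequence of Theorem~\ref{thm.main}.

\begin{corollary}
Let $\Omega_1$ and $\Omega_2$ satisfy Assumption~\ref{hyp}, with $\Omega_1$ analytic or generic. If $H_{C_3}(\varkappa,\Omega_1)=H_{C_3}(\varkappa,\Omega_2)$ for all large $\varkappa$, then the two domains are isometric.
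\end{corollary}

\begin{remark}\label{rem.common}
We use only the following consequence of \eqref{eq.equal} and \eqref{eq.rough}: for all large $B$, the two operators have a common eigenvalue of the form $\Theta_0B+\OO(B^{1/2})$. Both theorems hold under this weaker hypothesis. We do not know whether Theorem~\ref{thm.main} holds for every smooth $\Omega_1$, or for domains with holes.
\end{remark}

\subsection{Organization of the paper and strategy of the proofs}
Two classical facts guide the proof. The levels of an oscillator may be analytic continuations of one another (Bender and Wu \cite{BW}, see also \cite{EG}), and the bands of a periodic operator communicate through complex quasi-momenta (Kohn \cite{Ko}). Here the quasi-momentum is the flux $B|\Omega|$. An imaginary part of $B$ of order $B^{1/4}$ compensates for the cost of tunneling once around $\Gamma$.
\begin{enumerate}[-]
\item Section~\ref{sec.1D} collects the properties of the de Gennes operator.
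\item In Section~\ref{sec.tub}, we localize the eigenfunctions near $\Gamma$ for complex $B$. We introduce a model in which the flux is an independent variable.
\item In Section~\ref{sec.eff}, we reduce this model to a Schr\"odinger operator on $\Gamma$.
\item In Section~\ref{sec.floq}, we encode its low-lying spectrum in a polynomial of degree two.
\item Section~\ref{sec.cont} is the heart of the paper. We show that the analytic continuation of the ground state energy approaches every low energy many times. By interpolation, the polynomials of the two domains almost coincide, and Theorem~\ref{thm.smooth} follows.
\item In Section~\ref{sec.wells}, we recover the curvature well by well, adapting the Abel inversion of \cite{CdV2}.
\end{enumerate}

\section{The de Gennes operator in one dimension}\label{sec.1D}

Let $\mathfrak h_\xi$ be the Neumann realization of $-\partial_\tau^2+(\tau-\xi)^2$ on $\R_+$, and let $\mu(\xi)$ be its lowest eigenvalue. The following facts can be found in \cite[Section~3.2]{FH}. The eigenvalue $\mu$ is simple and analytic. It tends to $+\infty$ at $-\infty$ and to $1$ at $+\infty$. It attains its minimum $\Theta_0$ at a single point $\xi_0$, and $c_0:=\mu''(\xi_0)/2>0$. The positive normalized ground state $\varphi$ of $\mathfrak h_{\xi_0}$ belongs to the Schwartz class $\mathcal S=\mathcal S(\overline{\R_+})$. With $C_1=\varphi(0)^2/3$, it satisfies
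\begin{equation}\label{eq.moments}
\int(\tau-\xi_0)\varphi^2\,d\tau=0\,,\quad\int(\tau-\xi_0)^2\varphi^2\,d\tau=\frac{\Theta_0}2\,,\quad\int(\tau-\xi_0)^3\varphi^2\,d\tau=\frac{C_1}2\,.
\end{equation}
For $\eta\in\R$, we put $\|u\|_\eta^2=\|u'\|^2+\|(\eta+\tau-\xi_0)u\|^2+\|u\|^2$.

\begin{lemma}\label{lem.1D}
There exists $c>0$ such that, for all $\eta\in\R$ and all $u=f\varphi+u^\perp$ in the form domain, with $f\in\CC$ and $u^\perp\perp\varphi$,
\[
\|u'\|^2+\|(\eta+\tau-\xi_0)u\|^2-\Theta_0\|u\|^2\geq c\big(\eta^2|f|^2+\|u^\perp\|_\eta^2\big)\,.
\]
\end{lemma}

\begin{proof}
For small $\eta$, write $u=g\varphi_\eta+v$, where $\varphi_\eta$ is the ground state of $\mathfrak h_{\xi_0-\eta}$ and $v\perp\varphi_\eta$. The left-hand side is at least $c(\eta^2|g|^2+\|v\|_\eta^2)$. The claim follows since $\|\varphi_\eta-\varphi\|_\eta=\OO(\eta)$.

For the other values of $\eta$, $\mu(\xi_0-\eta)-\Theta_0$ has a positive lower bound, so the left-hand side is at least $c\|u\|_\eta^2$. It remains to observe that
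\[
\eta f=\langle(\eta+\tau-\xi_0)u,\varphi\rangle-\langle u,(\tau-\xi_0)\varphi\rangle=\OO(\|u\|_\eta)
\]
and that $\|\varphi\|_\eta\leq C(1+|\eta|)$.
\end{proof}

\section{Reduction to a neighborhood of the boundary}\label{sec.tub}

Let $\hbar>0$ be small, and set $B_0=\hbar^{-4}$ and $T=\hbar^{-2/3}$. Given two constants $M,K>0$, we consider complex parameters such that
\begin{equation}\label{eq.range}
|B-B_0|\leq\hbar^{-5/2}\,,\qquad|E|\leq M\,,\qquad|\im\beta|\leq K/\hbar\,.
\end{equation}
The variable $\beta$ will carry the flux. The spectral parameter is always written as
\begin{equation}\label{eq.lambda}
\lambda=\Theta_0B+c_0\hbar^{-2}E\,.
\end{equation}
The constants $c,C>0$ may depend on $\Omega$, $\alpha$, $M$ and $K$. All statements hold for $\hbar$ small enough, uniformly in \eqref{eq.range}. Note that $T^2=\hbar^{-4/3}$ is much larger than $\hbar^{-1}$.

\subsection{Gaussian decay}

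\begin{lemma}\label{lem.gauss}
Suppose that $|\im B|\leq K/\hbar$ and that $\mathcal L_Bu=\lambda u$, with $\|u\|=1$. Then $|u|+|\nabla u|\leq e^{-cT^2}$ at the points of $\Omega$ such that $\dist(x,\Gamma)\geq\hbar^2T/2$.
\end{lemma}

\begin{proof}
Consider the kernel
\[
G(x,y)=e^{iB\mathbf A(y)\cdot x}\int_0^\infty\frac{e^{t\lambda/B}}{4\pi\sinh t}\exp\Big(-\frac B4|x-y|^2\coth t\Big)dt\,.
\]
If $B>0$ and $\lambda<B$, Mehler's formula gives $v=G\big((-i\nabla-B\mathbf A)^2-\lambda\big)v$ for all $v\in\mathcal C_c^\infty(\R^2)$. By analyticity, this identity persists when $\re B>0$ and $\re(\lambda/B)<1$, which is our case.

We take $v=\chi u$, where $\chi$ vanishes for $\dist(x,\Gamma)\leq\hbar^2T/8$ and equals $1$ for $\dist(x,\Gamma)\geq\hbar^2T/4$. Since $\|u\|_{H^1}\leq C|B|$, the commutator $[\mathcal L_B,\chi]u$ is $\OO(\hbar^{-C})$ in $L^2$. For $x,y\in\Omega$ with $|x-y|\geq\hbar^2T/4$, we have $|G|+|\nabla_xG|\leq e^{C/\hbar-cT^2}$. The lemma follows.
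\end{proof}

\subsection{Boundary coordinates}
Let $t=\dist(x,\Gamma)$. In the coordinates $(s,t)$, the metric near $\Gamma$ is $(1-t\kappa)^2ds^2+dt^2$. The one-forms $\mathbf A\cdot dx$ and
\[
\Big(\frac{|\Omega|}L-t+\frac{\kappa(s)t^2}2\Big)ds
\]
have the same differential and the same integral over $\Gamma$. Their difference is therefore $d\omega$, for a smooth real function $\omega$ defined near $\Gamma$. We replace $u$ by $e^{-iB\omega}u$ and set $t=\hbar^2\tau$.

\subsection{The rescaled operator}
As in \cite{BHR}, we truncate the coefficients and work on the half-cylinder $(\R/L\Z)\times\R_+$. Let $\tau_T=\min(\tau,T)$ and $b=B/B_0$, so that $|b-1|\leq\hbar^{3/2}$. With $D_s=-i\partial_s$, we define
\[
a=1-\hbar^2\kappa\tau_T\,,\qquad r=(b-1)\tau_T-\tfrac12b\hbar^2\kappa\tau_T^2\,,
\]
\[
X_\beta=\hbar\Big(D_s-\frac{\beta|\Omega|}L\Big)+\frac{\xi_0}\hbar\,,\qquad\Pi=\hbar X_\beta+\tau-\xi_0+r\,.
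\]
Let $\V$ be the space of the functions $u$ such that $u$, $\partial_\tau u$ and $(\hbar^2D_s+\tau)u$ are in $L^2$. We define $P=P(B,\beta,E):\V\to\V'$ by
\begin{equation}\label{eq.P}
\langle Pu,v\rangle=\iint\Big(a\,\partial_\tau u\,\overline{\partial_\tau v}+a^{-1}\Pi u\,\overline{\Pi^*v}-(b\Theta_0+c_0\hbar^2E)\,a\,u\bar v\Big)ds\,d\tau+\hbar^2\alpha\int_{\tau=0}u\bar v\,ds\,,
\end{equation}
where $\Pi^*$ is the formal adjoint of $\Pi$. When $\beta=B$, this is the expression of $\hbar^2(\mathcal Q_B-\lambda)$ in the region $\tau<T$.

The family $P$ is holomorphic, and $P(B,\beta,E)^*=P(\bar B,\bar\beta,\bar E)$. Multiplication by $e^{2i\pi s/L}$ conjugates $P(B,\beta,E)$ to $P(B,\beta+2\pi/|\Omega|,E)$. We put $X=X_{\re\beta}$ and $\Pi_0=\hbar X+\tau-\xi_0$, and we use the norms
\[
\|u\|_\V^2=\|\partial_\tau u\|^2+\|\Pi_0u\|^2+\|u\|^2\,,\qquad\|f\|_{(k)}=\|(1+X^2)^{k/2}f\|_{L^2(\R/L\Z)}\,.
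\]
By periodicity, we may assume in the estimates that $X=\hbar(D_s-\vartheta)$ with $0\leq\vartheta\leq2\pi/L$.

\subsection{Spectral reduction}
For $B=\beta=B_0$ and $E=0$, the form \eqref{eq.P} defines a self-adjoint operator in $L^2(a\,ds\,d\tau)$. We write its min-max values as $c_0\hbar^2E_n$. Lemma~\ref{lem.garding} below shows that $E_1$ is bounded from below uniformly in $\hbar$, and that at most $C/\hbar$ of the $E_n$ are smaller than $M$.

\begin{proposition}\label{prop.red}
\begin{enumerate}[\rm i)]
\item If $|\im B|\leq K/\hbar$ and $\lambda$ is an eigenvalue of $\mathcal L_B$, there exists $v\in\V\setminus\{0\}$ such that $\|P(B,B,E)v\|_{L^2}\leq e^{-cT^2}\|v\|_{L^2}$.
\item We have $\lambda_n(B_0)=\Theta_0B_0+c_0\hbar^{-2}E_n+\OO(\hbar^\infty)$, uniformly as long as $E_n\leq M$ or $\lambda_n(B_0)\leq\Theta_0B_0+c_0\hbar^{-2}M$.
\end{enumerate}
\end{proposition}

\begin{proof}
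For i), we cut off the eigenfunction between $\tau=T/2$ and $\tau=T$ and use Lemma~\ref{lem.gauss}. The factor $e^{-iB\omega}$ changes the norms by at most $e^{C/\hbar}$.

For ii), recall that $\|\partial_\tau u\|^2+\|\Pi_0u\|^2\geq\|u\|^2$ when $u$ vanishes at $\tau=0$. Since $\Theta_0<1$, and since $a-1$ and $r$ tend uniformly to $0$, the usual normal Agmon estimate \cite[Section~8.2]{FH} applies to the model. Its low-lying eigenfunctions are thus $\OO(e^{-cT})$ in form norm on $\{\tau\geq T/2\}$. Those of $\mathcal L_{B_0}$ are controlled by Lemma~\ref{lem.gauss}. On each side their number is polynomially bounded in $\hbar^{-1}$. We cut them off and apply the min-max principle in both directions.
\end{proof}

\section{The effective operator on the boundary}\label{sec.eff}

The effective potential is
\begin{equation}\label{eq.U}
U(s)=\frac{C_1}{c_0}\big(3\alpha-\kappa(s)\big)\,.
\end{equation}
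To include exponential weights, we denote by $P^w$ the operator obtained from $P$ by replacing $X_\beta$ with $X+w(s)$. Here $w$ ranges over a bounded subset of $\mathcal C^\infty(\R/L\Z;\CC)$. Thus $P=P^{w_\beta}$, with the constant $w_\beta=-i\hbar|\Omega|\im\beta/L$. For $u\in\V$, we always write
\[
u(s,\tau)=f(s)\varphi(\tau)+u^\perp(s,\tau)\,,\qquad f(s)=\int_0^\infty u(s,\tau)\varphi(\tau)\,d\tau\,.
\]
In this section, $\kappa$ may be any smooth periodic function.

\subsection{A G\aa rding inequality}

\begin{lemma}\label{lem.garding}
Let $\mathsf n(u)^2=\hbar^2\|f\|_{(1)}^2+\|u^\perp\|_\V^2$. Then
\[
\re\langle P^wu,u\rangle\geq c\,\mathsf n(u)^2-C\hbar^2\|f\|^2\,.
\]
In particular, $P^w$ is a Fredholm operator of index $0$. Moreover, for every $k\geq0$,
\begin{equation}\label{eq.lower}
\|u\|_\V=1\quad\text{and}\quad\|P^wu\|_{\V'}\leq\hbar^2\quad\Longrightarrow\quad\|f\|_{(-k)}\geq c_k>0\,.
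\end{equation}
\end{lemma}

\begin{proof}
With $p=\hbar w+r$, we have $\Pi u\,\overline{\Pi^*u}=|\Pi_0u|^2+2p\re(\bar u\,\Pi_0u)+p^2|u|^2$. Hence
\[
\langle P^wu,u\rangle=\|\partial_\tau u\|^2+\|\Pi_0u\|^2-\Theta_0\|u\|^2+\mathsf e(u,u)\,.
\]
By Lemma~\ref{lem.1D}, applied to each Fourier mode, the sum of the first three terms is at least $c(\hbar^2\|Xf\|^2+\|u^\perp\|_\V^2)$. The remainder $\mathsf e$ consists of a boundary term of order $\hbar^2$ and of a form in $(u,\partial_\tau u,\Pi_0u)$ whose coefficients are bounded by $C\min(\hbar^{2/3},\hbar(1+\tau)^2)$.

We expand $\mathsf e$ by using $u=f\varphi+u^\perp$ and $\Pi_0(f\varphi)=f(\tau-\xi_0)\varphi+\hbar(Xf)\varphi$. The terms containing $u^\perp$ or $\hbar Xf$ are bounded by
\[
C\hbar^{2/3}\mathsf n(u)^2+C\hbar\|f\|\,\mathsf n(u)\,.
\]
The remaining term is the integral of $|f(s)|^2$ against
\[
2\hbar w\int(\tau-\xi_0)\varphi^2d\tau+(b-1)\Big(2\int\tau(\tau-\xi_0)\varphi^2d\tau-\Theta_0\Big)+\OO(\hbar^2)\,,
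\]
which is $\OO(\hbar^2)$ by \eqref{eq.moments}. This proves the inequality.

For fixed $\hbar$, the norm $\mathsf n$ is equivalent to that of $\V$, and $u\mapsto f$ is compact from $\V$ to $L^2$. This gives the Fredholm property. Finally, the hypotheses in \eqref{eq.lower} yield $\mathsf n(u)\leq C\hbar$. Hence $\|f\|_{(1)}\leq C$ and $\|f\|\geq c$, and we conclude by interpolation.
\end{proof}

\subsection{A normal form}

\begin{lemma}\label{lem.normal}
There exist an even integer $m$ and real polynomials $\ell(U,E)$ and $W(U,E)$, depending only on $\alpha$, with the following properties.
\begin{enumerate}[\rm i)]
\item There is a linear map $J$ such that $\|Jg-g\varphi\|_\V\leq C\hbar\|g\|_{(m)}$ and
\[
\big\|P^wJg-c_0\hbar^2\varphi\,\big((X+w)^2+U-E\big)g\big\|_{\V'}\leq C\hbar^{5/2}\|g\|_{(m)}\,.
\]
\item Let $B=\beta=B_0$, let $E$ be real, and set
\begin{equation}\label{eq.H}
H=\big(X+\hbar\,\ell(U,E)\big)^2+U-E+\hbar^2W(U,E)\,.
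\end{equation}
There are a linear map $J$ with $\|Jg-g\varphi\|_\V\leq C\hbar\|g\|_{(m)}$ and a semiclassical differential operator $Z=1+\OO(\hbar)$ of order two such that
\[
\|PJg-c_0\hbar^2\varphi\,ZHg\|_{\V'}\leq C\hbar^5\|g\|_{(m)}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: formal reduction.} Suppose first that $b=1$. We give weight $1$ to $Y=\hbar(X+w)$, and weight $2$ to $k=\hbar^2\kappa$, $e=\hbar^2E$ and $\gamma=\hbar^2\alpha$. We treat $Y$ and $k$ as non-commuting variables. A monomial of weight $j$ is $\OO(\hbar^j)$ from $\|\cdot\|_{(j)}$ to $L^2$.

Replacing $\tau_T$ by $\tau$ and expanding $a^{-1}$, we get a formal series $\sum P_j$, with $P_j$ of weight $j$, $P_0=\mathfrak h_{\xi_0}-\Theta_0$ and $P_1=2(\tau-\xi_0)Y$. Its coefficients are real operators from $\mathcal S$ to $\mathcal S\oplus\CC\delta_0$. If $F$ belongs to the latter space and $\langle F,\varphi\rangle=0$, the equation $P_0\psi=F$ has a unique solution $\psi\in\mathcal S$ orthogonal to $\varphi$. We can therefore solve
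\[
\Big(\sum P_j\Big)\mathsf J=c_0\,\varphi\,Q\,,\qquad\mathsf J=\varphi+\sum_{j\geq1}\psi_j\,,\quad\psi_j\perp\varphi\,,\qquad Q=\sum_{j\geq1}Q_j\,,
\]
recursively in the weight, where $Q$ has real scalar coefficients. Since $c_0Q=\mathsf J^*(\sum P_j)\mathsf J$, the series $Q$ is invariant under the reversal of words.

By \eqref{eq.moments}, $Q_1=0$. In $c_0Q_2$, the coefficient of $Y^2$ is $\mu''(\xi_0)/2=c_0$, by second order perturbation theory. Those of $e$ and $\gamma$ are $-c_0$ and $\varphi(0)^2=3C_1$. That of $k$ is
\[
\int\Big(-\tau\varphi'^2+\big(\tau(\tau-\xi_0)^2-\tau^2(\tau-\xi_0)+\Theta_0\tau\big)\varphi^2\Big)d\tau=-\frac{\varphi(0)^2}2+\int(\tau-\xi_0)^3\varphi^2d\tau=-C_1\,.
\]
Thus $Q_2=Y^2+\hbar^2(U-E)$.

When the series are truncated, the error has the order of the first omitted weight. Indeed, the functions of $\tau$ involved belong to $\mathcal S$, so the region $\tau\geq T$ contributes $\OO(\hbar^\infty)$.

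\smallskip
\emph{Step 2: proof of} i). For $b=1$, we truncate $\mathsf J$ after weight $2$. For general $b$, this leaves the additional term
\[
(b-1)\big(2\tau(\tau-\xi_0)-\Theta_0\big)\varphi\,g+\OO(\hbar^{5/2})\,.
\]
By \eqref{eq.moments}, its main part is orthogonal to $\varphi$. We cancel it, modulo $\OO(\hbar^{5/2})$, by adding $(b-1)\psi g$ to $Jg$, with a suitable $\psi\in\mathcal S$.

\smallskip
\emph{Step 3: proof of} ii). By symmetry, $Q_3=qY^3+\ell_0Y+Y\ell_0$, where $q\in\R$ and $\ell_0$ is a real linear form in $(k,e,\gamma)$. Let $\mathsf A=1-\frac q2Y+\mathsf A_2$, where $\mathsf A_2$ is a real linear form in $(Y^2,k,e,\gamma)$. The part of weight $3$ of $\mathsf AQ\mathsf A$ is $\ell_1Y+Y\ell_1$, with $\ell_1=\ell_0-\frac q2\hbar^2(U-E)$.

Since $[Y,k]=\OO(\hbar^4)$, the part of weight $4$ may be regarded, modulo $\OO(\hbar^5)$, as a commutative quadratic form in $(Y^2,k,e,\gamma)$. The contribution of $\mathsf A_2$ to it is $2\mathsf A_2Q_2$. By Euclidean division, we can choose $\mathsf A_2$ so that this form does not contain $Y$. Completing the square, we get
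\[
\mathsf AQ\mathsf A=\hbar^2H+\OO(\hbar^5)\,,
\]
with $H$ as in \eqref{eq.H}. We take for $J$ the truncation of $\mathsf J\mathsf A$ after weight $4$, and for $Z$ the truncation of $\mathsf A^{-1}$ after weight $2$.
\end{proof}

\subsection{Two consequences}

\begin{proposition}\label{prop.ell}
Let $\delta>0$, and suppose that $|(\xi+w(s))^2+U(s)-E|\geq\delta(1+\xi^2)$ for all real $s$ and $\xi$. Then $P^w$ is invertible and $\|(P^w)^{-1}\|_{\V'\to\V}\leq C_\delta\hbar^{-2}$.
\end{proposition}

\begin{proof}
Suppose that $\|u\|_\V=1$ and $\|P^wu\|_{\V'}=\varepsilon\hbar^2$ with $\varepsilon\leq1$. We apply Lemma~\ref{lem.normal}~i) to the adjoint of $P^w$, which has the same form, and pair the result with $u$. This gives
\[
\big\|\big((X+w)^2+U-E\big)f\big\|_{(-m)}\leq C(\varepsilon+\hbar^{1/2})\,.
\]
By the semiclassical elliptic estimate \cite{Zw}, $\|f\|_{(-m)}\leq C_\delta(\varepsilon+\hbar^{1/2})$. In view of \eqref{eq.lower}, $\varepsilon$ has a positive lower bound. Since the index is $0$, the proof is complete.
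\end{proof}

\begin{proposition}\label{prop.count}
Fix $E\in\R$, an integer $p\geq1$ and a sequence $\hbar\to0$. Along this sequence, at least $p$ of the numbers $E_n$ are $E+\OO(\hbar^3)$ if and only if at least $p$ eigenvalues of $H$ are $\OO(\hbar^3)$.
\end{proposition}

\begin{proof}
On the span of $p$ such eigenfunctions of $H$, we have $\|g\|_{(m)}\leq C\|g\|$. By Lemma~\ref{lem.normal}~ii), $J$ maps this span onto a space of dimension $p$ on which $\|Pu\|_{\V'}\leq C\hbar^5\|u\|$. The spectral theorem gives one implication.

Conversely, let $u$ be in the span of $p$ such eigenfunctions of the model, with $\|u\|_\V=1$. Then $Pu=\OO(\hbar^5)$, and pairing with $Jg$ gives $\|HZ^*f\|_{(-m)}\leq C\hbar^3$. On the other hand, $\|Z^*f\|_{(-m)}\geq c$ by \eqref{eq.lower}. The norm $\|\cdot\|_{(-m)}$ is uniformly equivalent to $\|(H+C)^{-m/2}\cdot\|$, so the spectral theorem applies again.
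\end{proof}

\section{Floquet multipliers}\label{sec.floq}

From now on, given $M$, we choose $K$ such that $(K|\Omega|/L)^2\geq2(M+\max|U|)+1$. For $E<\min U$, we introduce the tunneling action of one turn around the boundary, divided by the area:
\begin{equation}\label{eq.sigma}
\sigma(E)=\frac1{|\Omega|}\int_\Gamma\sqrt{U-E}\,ds\,.
\end{equation}

\begin{proposition}\label{prop.F}
There is a polynomial $F(B,E,z)$, monic of degree two in $z$ and holomorphic in $(B,E)$, with the following properties.
\begin{enumerate}[\rm i)]
\item Its roots are the numbers $e^{i|\Omega|\beta}$ such that $|\im\beta|<K/\hbar$ and $P(B,\beta,E)$ is not invertible. In particular, their moduli lie between $e^{-C/\hbar}$ and $e^{C/\hbar}$.
\item If $|\im B|\leq K/\hbar$ and $\lambda$ is an eigenvalue of $\mathcal L_B$, then $|\im B|<K/\hbar$ and
\[
|F(B,E,e^{i|\Omega|B})|\leq e^{-cT^2}\,.
\]
\item For $E$ in a compact subset of $[-M,\min U)$, the numbers $\beta$ in {\rm i)} satisfy $\hbar|\im\beta|=\sigma(E)+o(1)$. If, in addition, $B$ is real, the roots are $\rho$ and $1/\bar\rho$, with $|\rho|\geq e^{c/\hbar}$.
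\item The zeros of $E\mapsto F(B_0,E,e^{i|\Omega|B_0})$ are the numbers $E_n$ in $[-M,M]$, with their multiplicities.
\end{enumerate}
\end{proposition}

\begin{proof}
On the lines $|\im\beta|=K/\hbar$, we have $|(\xi+w_\beta)^2|=\xi^2+(K|\Omega|/L)^2$. Proposition~\ref{prop.ell} gives
\begin{equation}\label{eq.lines}
\|P^{-1}\|_{L^2\to L^2}\leq C\hbar^{-2}\qquad\text{when }|\im\beta|=K/\hbar\,.
\end{equation}

We use the following facts of analytic Fredholm theory \cite{GS}. Near each point, $P$ is equivalent, by holomorphic invertible factors, to the direct sum of an identity and a square matrix. If $\Delta$ is the determinant of this matrix, then $\Delta$ vanishes exactly where $P$ is not invertible, and $\Delta P^{-1}$ is holomorphic. The order of vanishing of $\Delta$ in one variable does not depend on the reduction. For a self-adjoint eigenvalue problem, it is the multiplicity of the eigenvalue.

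Fix $(B,E)$, and let $\beta_j$ be the zeros in the strip, taken modulo $2\pi/|\Omega|$ and repeated according to their order. By \eqref{eq.lines}, they are finitely many and cannot reach the boundary of the strip. We put $F=\prod_j(z-e^{i|\Omega|\beta_j})$. By the Weierstrass preparation theorem, $F$ has constant degree and holomorphic coefficients. Locally, $F(B,E,e^{i|\Omega|\beta})$ equals $\Delta$ up to a non-vanishing holomorphic factor. This gives i) and iv).

To compute the degree, we replace $(\kappa,\alpha)$ by $(t\kappa,t\alpha)$, with $t\in[0,1]$. Estimate \eqref{eq.lines} persists, so the degree does not change. For $t=0$, $B=B_0$ and $E=0$, the operator $P$ is the direct sum of the operators $\mathfrak h_{\xi_0-\eta_n}-\Theta_0$, where
\[
\eta_n=\xi_0+\hbar^2(2\pi n-\beta|\Omega|)/L\,,\qquad n\in\Z\,,\qquad\im\eta_n=\OO(\hbar)\,.
\]
If $\eta_n$ is not small, this operator has positive real part. If $\eta_n$ is small, its only small eigenvalue is $c_0\eta_n^2(1+\OO(\eta_n))$. There is thus one zero $\beta$ per period, of order two, and $\deg F=2$.

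The function $\beta\mapsto F(B,E,e^{i|\Omega|\beta})P^{-1}$ is holomorphic in the strip, and its norm on $L^2$ is periodic. By \eqref{eq.lines} and the maximum principle, this norm is at most $e^{C/\hbar}$. Together with \eqref{eq.lines} and Proposition~\ref{prop.red}~i), this proves ii).

For iii), let $\theta=\hbar\im\beta/\sigma(E)$ and $w=-i\theta\sqrt{U-E}$. The functions $w$ and $w_\beta$ have the same mean. Hence $P$ is conjugate to $P^w$ by a weight $e^{\phi(s)/\hbar}$, with $\phi$ periodic. The symbol
\[
(\xi+w)^2+U-E=\big(\xi-i(\theta-1)\sqrt{U-E}\big)\big(\xi-i(\theta+1)\sqrt{U-E}\big)
\]
is elliptic when $|\theta|$ stays away from $1$. By Proposition~\ref{prop.ell}, the roots satisfy $|\theta|=1+o(1)$, and in particular they are not on the unit circle. For real $B$ and $E$, the identity $P(B,\beta,E)^*=P(B,\bar\beta,E)$ shows that they are exchanged by $z\mapsto1/\bar z$.
\end{proof}

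\section{From the ground state to the excited states}\label{sec.cont}

We now consider two domains satisfying \eqref{eq.equal}, and we attach an index $j\in\{1,2\}$ to the objects defined above. We fix $M_0$ so large that, for small $\hbar$:
\begin{enumerate}[-]
\item $\max|U_j|\leq M_0-2$ and $E_1^{(j)}\geq-M_0+1$;
\item for each real $B$ in \eqref{eq.range}, the two operators have a common eigenvalue \eqref{eq.lambda} with $|E|\leq M_0$.
\end{enumerate}
The second condition can be met by Remark~\ref{rem.common}. We take $M=7M_0$, and a constant $K$ suitable for both domains.

\subsection{Analytic continuation of the common eigenvalue}

\begin{lemma}\label{lem.cont}
Let $d=\hbar^{-5/4}$, let $|E_0|\leq M_0$, and let $B_*$ be real with $|B_*-B_0|\leq\frac12\hbar^{-5/2}$. There exists $B\in\CC$ such that $|\re B-B_*|\leq d$, $|\im B|\leq K/\hbar$ and, for $j=1,2$, the number $e^{i|\Omega_j|B}$ is within $e^{-cT^2}$ of a root of $F_j(B,E_0,\cdot)$.
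\end{lemma}

\begin{proof}
Let $\Sigma_j\subset\CC^2$ be the set of the pairs $(B,\lambda)$ such that $\lambda$ is an eigenvalue of $\mathcal L_B$ in $\Omega_j$. By analytic Fredholm theory, it is a closed analytic curve. The analytic set $\Sigma_1\cap\Sigma_2$ is the union of a discrete set and of a closed analytic set $\mathcal C$ of pure dimension one \cite{Ch}. We describe $\mathcal C$ in the coordinates $(B,E)$ of \eqref{eq.lambda}. Over all real $B$ near $B_*$, except possibly countably many, $\mathcal C$ has a point with $|E|\leq M_0$. Since $\mathcal C$ is closed, it contains a point $(B_*,E_*)$ with $|E_*|\leq M_0$.

Consider the box
\[
\mathcal B=\{|\re B-B_*|\leq d\,,\ |\im B|\leq K/\hbar\,,\ |E|\leq M\}\,.
\]
We claim that $\mathcal C\cap\mathcal B$ contains a point with $|E-E_0|\leq e^{-1/\hbar^2}$. The argument is of Phragm\'en--Lindel\"of type. If the claim fails, the function
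\[
\Psi(B,E)=\frac1{E-E_0}\exp\Big(-\cosh\frac{\hbar(B-B_*)}K\Big)
\]
is holomorphic near $\mathcal C\cap\mathcal B$, and $|\Psi(B_*,E_*)|\geq1/(2eM_0)$. Recall that $\re\cosh(x+iy)\geq\frac12\cosh x$ for $|y|\leq1$. We examine the three parts of $\mathcal C\cap\partial\mathcal B$.
\begin{enumerate}[-]
\item There is no point with $|\im B|=K/\hbar$, by Proposition~\ref{prop.F}~ii).
\item If $|E|=M$, then $|\Psi|\leq1/(6M_0)<1/(2eM_0)$.
\item If $|\re B-B_*|=d$, then $|\Psi|\leq\exp\big(\hbar^{-2}-\frac12\cosh(\hbar^{-1/4}/K)\big)=o(1)$.
\end{enumerate}
This contradicts the maximum principle on the analytic curve $\mathcal C$, and the claim is proved.

At the point so obtained, Proposition~\ref{prop.F}~ii) applies to both domains. Since $\partial_EF_j=\OO(e^{C/\hbar})$ by Cauchy's inequality, we get $|F_j(B,E_0,e^{i|\Omega_j|B})|\leq e^{-cT^2}$. It remains to recall that $F_j$ is monic of degree two.
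\end{proof}

\subsection{Proof of Theorem~\ref{thm.smooth} i)}
Let $E_0\in\mathcal I:=[-M_0,-M_0+1]$, and let $B$ be given by Lemma~\ref{lem.cont}. By Proposition~\ref{prop.F}~i) and iii), we have $\hbar|\im B|=\sigma_j(E_0)+o(1)$ for both values of $j$. Thus $\sigma_1=\sigma_2$ on $\mathcal I$ and, by analyticity, on $(-\infty,-M_0]$. Expanding \eqref{eq.sigma} as $E\to-\infty$, we find
\[
\frac1{|\Omega_1|}\int_{\Gamma_1}U_1^n\,ds=\frac1{|\Omega_2|}\int_{\Gamma_2}U_2^n\,ds\qquad\text{for all }n\geq0\,.
\]
By \eqref{eq.U}, the same identities hold with $\kappa_j$ in place of $U_j$. Since $\int\kappa_j\,ds=2\pi$, the case $n=1$ gives $|\Omega_1|=|\Omega_2|$. Hence the perimeters and all the moments of the curvature agree.\qed

\subsection{Comparison of the two polynomials}

\begin{proposition}\label{prop.close}
The coefficients of $F_1(B_0,E,\cdot)-F_2(B_0,E,\cdot)$ are $\OO\big(\exp(-c\hbar^{-6/5})\big)$, uniformly for $|E|\leq M/2$.
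\end{proposition}

\begin{proof}
Fix $E_0\in\mathcal I$, and let $\mathcal R(B)$ be the resultant of $F_1(B,E_0,\cdot)$ and $F_2(B,E_0,\cdot)$. It is holomorphic and bounded by $e^{C/\hbar}$ for $|B-B_0|\leq\hbar^{-5/2}$.

Let $N=\lfloor\hbar^{-6/5}\rfloor$, so that $Nd\leq\hbar^{1/20}\hbar^{-5/2}$. We apply Lemma~\ref{lem.cont} with $B_*=B_0+3kd$, for $1\leq k\leq N$. This yields points $B_1,\dots,B_N$ such that
\[
|B_k-B_l|\geq|k-l|\,d\,,\qquad|B_k-B_0|\leq5Nd\,.
\]
Since the areas are equal, both polynomials have, at $B=B_k$, a root close to the same number $e^{i|\Omega_1|B_k}$. Therefore $|\mathcal R(B_k)|\leq e^{-cT^2}$. Hermite's interpolation formula reads
\[
\mathcal R(B_0)=\sum_{k=1}^N\mathcal R(B_k)\prod_{\substack{1\leq l\leq N\\ l\neq k}}\frac{B_0-B_l}{B_k-B_l}+\frac1{2i\pi}\oint_{|\zeta-B_0|=\hbar^{-5/2}}\frac{\mathcal R(\zeta)}{\zeta-B_0}\prod_{l=1}^N\frac{B_0-B_l}{\zeta-B_l}\,d\zeta\,.
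\]
The products in the sum are bounded by $(5N)^{N-1}/((k-1)!\,(N-k)!)\leq C^N$. Since $\hbar^{-1}\ll N\ll T^2$, we obtain
\[
|\mathcal R(B_0)|\leq C^Ne^{-cT^2}+e^{C/\hbar}(10\hbar^{1/20})^N\leq e^{-N}\,.
\]

By Proposition~\ref{prop.F}~iii), the roots of $F_j(B_0,E_0,\cdot)$ are $\rho_j$ and $1/\bar\rho_j$, with $|\rho_j|$ large. Hence
\[
|\mathcal R(B_0)|=|\rho_1-\rho_2|^2\,\frac{|\rho_1-1/\bar\rho_2|\,|\rho_2-1/\bar\rho_1|}{|\rho_1\rho_2|}\geq\frac14|\rho_1-\rho_2|^2\,.
\]
So both roots are close, and the coefficients of $F_1-F_2$ at $B=B_0$ are $\OO(e^{-N/3})$ on $\mathcal I$. These coefficients are holomorphic and bounded by $e^{C/\hbar}$ for $|E|\leq M$. We conclude by the two-constants theorem in this disk slit along $\mathcal I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.smooth} ii)}
Let $D_j(E)=F_j(B_0,E,e^{i|\Omega_1|B_0})$. We have $|D_1|\leq e^{C/\hbar}$ and, by Proposition~\ref{prop.F}~iii), $|D_1(-M_0)|\geq1$. By Jensen's inequality, $D_1$ has at most $C/\hbar$ zeros in $\{|E|\leq3M/4\}$. We divide by these zeros and use Harnack's inequality. For $0<\delta<1$, this gives
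\[
|D_1(E)|\geq(\delta/C)^{C/\hbar}\qquad\text{if }|E|\leq M/2\text{ and }\dist(E,D_1^{-1}(0))\geq\delta\,.
\]
For $\delta=\hbar^k$, with $k$ fixed, this exceeds $|D_1-D_2|$ by Proposition~\ref{prop.close}.

The zeros of $D_j$ are the real numbers $E_n^{(j)}\geq-M_0+1$. Let $x\in(-M_0,2M_0]$ be at distance at least $\delta$ from the zeros of $D_1$. Rouch\'e's theorem, on the circle with diameter $[-M_0,x]$, shows that $D_1$ and $D_2$ have the same number of zeros below $x$. Every subinterval of length $C\delta/\hbar$ contains such a point $x$. Since $k$ is arbitrary,
\begin{equation}\label{eq.En}
E_n^{(1)}-E_n^{(2)}=\OO(\hbar^\infty)\qquad\text{uniformly for }\min(E_n^{(1)},E_n^{(2)})\leq M_0\,.
\end{equation}
As $M_0$ can be taken arbitrarily large, Proposition~\ref{prop.red}~ii) concludes the proof.\qed

\section{Mini-wells and reconstruction of the boundary}\label{sec.wells}

If $\kappa_1$ is constant, Theorem~\ref{thm.smooth}~i) shows that the two domains are disks of the same radius. We exclude this case from now on.

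\subsection{Reminder of the Bohr--Sommerfeld rule}
Let $E\in(\min U,\max U)$ be a regular value of $U$. A \emph{well} at level $E$ is a connected component $I$ of $\{U<E\}$. Over an interval of regular values, the wells depend smoothly on $E$, and we use the same letter for such a family. We define
\[
\mathsf S_I(E)=2\int_I\sqrt{E-U}\,ds\,,\qquad\mathsf G_I(E)=\int_I\frac{U'^2\,ds}{\sqrt{E-U}}\,,\qquad\mathsf R_I(E)=-\frac{\mathsf G_I''(E)}{12}-\int_I\frac{W(U,E)\,ds}{\sqrt{E-U}}\,,
\]
and we put $\mathbf S_I=(\mathsf S_I,\mathsf R_I)$. These functions are smooth in $E$, and analytic if $U$ is.

On a proper arc of $\Gamma$, a change of gauge turns $H$ into $-\hbar^2\partial_s^2+U+\hbar^2W-E$. Near $0$, and modulo $\OO(\hbar^\infty)$, the spectrum of $H$ is the union, with multiplicities, of the spectra of the individual wells \cite{HS}. These are simple and given by the Bohr--Sommerfeld rule; see \cite{CdV1} and \cite[Section~6]{CdV2}, applied to the potential $U+\hbar^2W$. We use this rule in the following form. Along a sequence $\hbar\to0$, at least $p$ eigenvalues of $H$ are $\OO(\hbar^3)$ if and only if at least $p$ wells at level $E$ satisfy
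\begin{equation}\label{eq.BS}
\mathsf S_I(E)+\hbar^2\mathsf R_I(E)\in\pi\hbar(2\Z+1)+\OO(\hbar^3)\,.
\end{equation}

\subsection{Matching the wells}

\begin{proposition}\label{prop.match}
Let $E\in(\min U_1,\max U_1)$ be a regular value of $U_1$ and $U_2$. The lists of the pairs $\mathbf S_I(E)$ of the two domains coincide, with multiplicities.
\end{proposition}

\begin{proof}
Fix $x>0$ and $y\in\R$, and define $\hbar_n\to0$ by $x+\hbar_n^2y=\pi(2n+1)\hbar_n$. For a well $I$ of either domain, let $t_I=\mathsf S_I(E)/x$. Then
\[
\frac{\mathsf S_I+\hbar_n^2\mathsf R_I}{\pi\hbar_n}=(2n+1)t_I+\frac{\hbar_n}\pi(\mathsf R_I-t_Iy)\,.
\]
By Dirichlet's approximation theorem, there is a subsequence along which $nt_I\to0$ modulo $1$, for all the wells simultaneously. Along it, \eqref{eq.BS} holds if $t_I$ is an odd integer and $\mathsf R_I=t_Iy$. Otherwise it fails by at least $c\hbar_n^2$.

By Proposition~\ref{prop.count} and \eqref{eq.En}, the number of wells for which $\mathbf S_I(E)$ is an odd multiple of $(x,y)$ is therefore the same for both domains. If the lists differed, we would get a contradiction by choosing, among the pairs $(x,y)$ with different multiplicities, one with the largest $x$.
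\end{proof}

\subsection{A class of rigid curvatures}
We view $U$ as a periodic function on $\R$. The following conditions are a variant of those in \cite{CdV2}. They allow symmetries, degenerate extrema and repeated critical values.

\begin{assumption}\label{hyp.rigid}
\begin{enumerate}[\rm i)]
\item The zeros of $U'$ have finite order. We denote the critical values by $y_0<\dots<y_\nu$.
\item If $\iota$ is an isometry of $\R$, and if $U\circ\iota$ and $U$ have the same Taylor series at one point, then $U\circ\iota=U$.
\item Let $I$ and $I'$ be wells over $(y_i,y_{i+1})$. If $\mathbf S_I(E)-\mathbf S_{I'}(E)=\OO((E-y)^\infty)$ as $E\downarrow y$, for some $y\in[y_i,y_{i+1})$, then $\mathbf S_I=\mathbf S_{I'}$ on $(y_i,y_{i+1})$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem.class}
Assumption~\ref{hyp.rigid} holds for every analytic boundary other than a circle, and for a generic smooth boundary.
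\end{lemma}

\begin{proof}
\emph{Analytic boundaries.} Only iii) with $y=y_i$ needs a proof. Let $t=E-y_i$. It suffices to show that, for small $t>0$, the components of $\mathbf S_I$ have the form $f_1(t)+f_2(t)\log t$, where $f_1$ and $f_2$ are convergent Puiseux series. Indeed, such a function cannot be $\OO(t^\infty)$ unless it is zero.

This class is stable under differentiation and integration. So we need only treat $\int_Ig\,(E-U)^{-1/2}ds$, with $g$ analytic. We take $U$ as the variable of integration. On each side of $y_i$, the resulting density is a convergent Puiseux series in $x=|U-y_i|$, with exponents $\gamma>-1$. The levels below $y_i-\delta$ give an analytic function of $t$. The levels above $y_i$ give a Puiseux series, by termwise integration.

There remains a series of integrals $\int_0^\delta x^\gamma(t+x)^{-1/2}dx$. On $(0,2t)$ we rescale $x$ by $t$. On $(2t,\delta)$ we expand in powers $(t/x)^n$ and integrate termwise. The non-zero denominators $\gamma-n+\frac12$ are bounded away from $0$, and the vanishing ones produce $\log t$. For small $\delta$ and $t$, the resulting series converge absolutely and have the required form.

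\smallskip
\emph{Generic boundaries.} By the multijet transversality theorem, the following holds on a residual set. The curvature is a Morse function with distinct critical values, $\kappa'$ and $\kappa'''$ have no common zero, and no two distinct points have the same $(\kappa,|\kappa'|,\kappa'')$. This gives i) and ii).

In the open set of the curves whose curvature is Morse with distinct critical values, the wells can locally be followed continuously. Let $I\neq I'$, let $D=\mathsf S_I-\mathsf S_{I'}$ and let $E\in[y_i,y_{i+1})$. At level $E$, at least one of the two wells, say $I$, is not reduced to a point, and its endpoints are not critical. We have $\mathsf S_I=\int_I\Phi(\kappa)\,ds$, with $\Phi(\kappa)=2\sqrt{E-U}$. The first variation of this integral under a normal displacement $v\in\mathcal C_c^\infty(I)$ is, up to a sign,
\[
\int_I\big(\partial_s^2[\Phi'(\kappa)]+\kappa^2\Phi'(\kappa)-\kappa\Phi(\kappa)\big)v\,ds\,.
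\]
The expression in parentheses blows up at the endpoints of $I$. Hence some displacement changes $D(E)$ to first order, without changing the critical values.

It follows that the condition $D(y_i)\neq0$ is open and dense. By parametric transversality, so is the condition that $D$ has only simple zeros in a given compact subinterval of $(y_i,y_{i+1})$. A countable intersection gives iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}
By Lemma~\ref{lem.class}, we may suppose that $U_1$ satisfies Assumption~\ref{hyp.rigid}. We shall use twice the following observation.

\smallskip
$(*)$ Consider finitely many smooth functions on an open interval, any two of which are identical or have only contacts of finite order. A smooth function which at each point agrees with one of them is equal to one of them throughout.
\smallskip

\subsubsection{Preliminary considerations}
The functions $U_1$ and $U_2$ have the same distribution. If $y$ is a critical value of $U_2$, the set $\{|U_2-y|<\delta\}$ has length at least $c\sqrt\delta$. Hence $y$ is one of the $y_i$. Each component of $\{y_i<U_2<y_{i+1}\}$ is thus mapped diffeomorphically onto $(y_i,y_{i+1})$, and there are finitely many of them per period. Since the distribution has no atom, each value $y_i$ is taken finitely many times per period.

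We prove the following statement by induction on $i$.

\smallskip
$(\mathrm H_i)$ On each component of $\{U_2<y_i\}$, we have $U_2=U_1\circ\iota$ for some isometry $\iota$ of $\R$.
\smallskip

If two such components are adjacent, the two functions $U_1\circ\iota$ have the same Taylor series at the common endpoint. They are then identical, by Assumption~\ref{hyp.rigid}~ii). Thus $(\mathrm H_\nu)$ implies that $\kappa_2(s)=\kappa_1(s_0\pm s)$ on $\R$, which proves the theorem. The statement $(\mathrm H_0)$ is empty.

\subsubsection{The induction step}
Assume $(\mathrm H_i)$, and consider a component of $\{U_2<y_{i+1}\}$. It consists of a compact interval $\Lambda$, on which $U_2\leq y_i$, and of two monotone branches. It defines a well $\tilde I$ over $(y_i,y_{i+1})$. Let $\tilde p_\pm(y)$ be the values of $|U_2'|$ at level $y$ on the right and left branches. By Proposition~\ref{prop.match}, Assumption~\ref{hyp.rigid}~iii) and $(*)$, there is a well $I'$ of $U_1$ such that $\mathbf S_{\tilde I}=\mathbf S_{I'}$ on $(y_i,y_{i+1})$.

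We shall compare $\tilde I$ with a well $I$ of $U_1$ which has the same shape below the level $y_i$. Let $p_\pm$ be the slopes of the branches of $I$, and put
\[
\delta_k=\tilde p_+^{\,k}+\tilde p_-^{\,k}-p_+^k-p_-^k\,,\qquad k=\pm1\,.
\]
For such a well,
\begin{equation}\label{eq.abel}
\mathsf S_{\tilde I}'-\mathsf S_I'=\int_{y_i}^E\frac{\delta_{-1}(y)\,dy}{\sqrt{E-y}}\,,\qquad\mathsf G_{\tilde I}-\mathsf G_I=\int_{y_i}^E\frac{\delta_1(y)\,dy}{\sqrt{E-y}}\,,
\end{equation}
and the terms containing $W$ differ by $\int_{y_i}^EW(y,E)\delta_{-1}(y)(E-y)^{-1/2}dy$. Recall that the Abel transform appearing in \eqref{eq.abel} is injective. We claim that $I$ can be chosen so that
\begin{equation}\label{eq.claim}
\mathbf S_{\tilde I}=\mathbf S_I\,,\qquad\delta_{-1}=0\,,\qquad\delta_1(y)=o(\sqrt{y-y_i})\quad\text{as }y\downarrow y_i\,.
\end{equation}

\emph{First case: $\Lambda$ is a point.} Then $\mathsf S_{I'}=\mathsf S_{\tilde I}\to0$ as $E\downarrow y_i$, so $I'$ shrinks to a local minimum of $U_1$. We take $I=I'$, and \eqref{eq.abel} gives $\delta_{-1}=0$. The two wells thus have the same length at every level. In particular, the minimum of $U_2$ has finite order. Consequently, $p_+/p_-$ and $\tilde p_+/\tilde p_-$ both tend to $1$ as $y\downarrow y_i$. Together with $\delta_{-1}=0$, this gives $\delta_1=o(p_+)=o(\sqrt{y-y_i})$.

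\emph{Second case: $\Lambda$ is not a point.} By $(\mathrm H_i)$ and the gluing argument above, we may assume, after an isometry, that $U_2=U_1$ on $\Lambda$. At each endpoint of $\Lambda$, the two functions have the same Taylor series, and it is not constant. Hence $\Lambda$ is also a component of $\{U_1\leq y_i\}$. We let $I$ be the well of $U_1$ containing it.

Near an endpoint where $U_1-y_i$ vanishes to order $q$, the functions $(U_j-y_i)^{1/q}$ are smooth coordinates on the branch, with the same Taylor series. It follows that $\tilde p_\pm-p_\pm$ and $\delta_{\pm1}$ are $\OO((y-y_i)^\infty)$, with all their derivatives. By \eqref{eq.abel},
\[
\mathbf S_{I'}-\mathbf S_I=\mathbf S_{\tilde I}-\mathbf S_I=\OO((E-y_i)^\infty)\,.
\]
Assumption~\ref{hyp.rigid}~iii) gives $\mathbf S_{\tilde I}=\mathbf S_I$, and then $\delta_{-1}=0$. This proves \eqref{eq.claim}.

\subsubsection{End of the proof}
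Since $\mathsf R_{\tilde I}=\mathsf R_I$ and $\delta_{-1}=0$, the function $\mathsf G_{\tilde I}-\mathsf G_I$ is affine. It is $o(E-y_i)$ by \eqref{eq.abel} and \eqref{eq.claim}. Hence it vanishes, and $\delta_1=0$. Two positive numbers are determined by their sum and the sum of their inverses, so
\[
\{\tilde p_+(y),\tilde p_-(y)\}=\{p_+(y),p_-(y)\}\qquad\text{for }y_i<y<y_{i+1}\,.
\]

If $p_+-p_-$ vanishes to infinite order at some level in $[y_i,y_{i+1})$, the Taylor series of $U_1$ at the two corresponding points are mirror images of each other. Then $p_+=p_-$ everywhere, by Assumption~\ref{hyp.rigid}~ii). We can therefore apply $(*)$, and $(\tilde p_+,\tilde p_-)$ is identically equal to $(p_+,p_-)$ or to $(p_-,p_+)$.

When $\Lambda$ is a point, a reflection reduces the second alternative to the first. When it is not, the second alternative forces $p_+-p_-$ to vanish to infinite order at $y_i$, so that $p_+=p_-$. In all cases, $\tilde p_\pm=p_\pm$. Integrating $ds=\pm dy/p_\pm(y)$, we find that $U_2$ coincides with $U_1$, up to an isometry, on the whole component. This proves $(\mathrm H_{i+1})$ and completes the proof of Theorem~\ref{thm.main}.\qed

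\end{document}
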